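\documentclass[a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}

\title{Infinite volume Gibbs states and universal critical behaviour\\ of lattice spin models with a convex constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

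\begin{abstract}
\noindent
We consider real spins on the torus $(\Z/L\Z)^d$, $d\ge3$, with a uniformly convex nearest neighbour interaction $V$ and a hard constraint $\sum_xU(\phi_x)=\rho L^d$, where $U$ is even and convex. The spherical model of Berlin and Kac and the short-range orthoplicial model are special cases. We determine the infinite volume Gibbs state for every density and external field, and prove that the whole class has the critical behaviour of the spherical model. In three dimensions we obtain the exponents $\beta=\frac12$, $\gamma=2$, $\delta=5$, $\nu=1$, $\eta=0$ with their amplitudes. We also show that at and near the critical density the rescaled field has a non-Gaussian limit which depends on neither $U$ nor $V$. It is a free field conditioned on its integrated Wick square. The proofs use no exact solution and no smallness assumption on the anharmonicity.
\end{abstract}

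\tableofcontents

\section{Introduction}\label{sec:intro}

This paper determines the large $L$ behaviour of the probability measures
\begin{equation}\label{eq:model}
\nu_L(\rho,h)[f]:=\frac1{Z_L}\int_{\R^\Lambda}d\phi\ e^{-H(\phi)+hM(\phi)}\,\delta\big(N(\phi)-\rho n\big)f(\phi).
\end{equation}
Here $\Lambda:=(\Z/L\Z)^d$ with $d\ge3$, $n:=L^d$, $\rho>0$ is the density, and $h\in\R$ is the external field. With $\nabla_j\phi_x:=\phi_{x+e_j}-\phi_x$, the energy, magnetization and particle number are
\[
H(\phi):=\sum_{x\in\Lambda}\sum_{j=1}^dV(\nabla_j\phi_x),\qquad M(\phi):=\sum_{x\in\Lambda}\phi_x,\qquad N(\phi):=\sum_{x\in\Lambda}U(\phi_x).
\]
The following assumptions are in force throughout.
\begin{itemize}
\item $V\in C^2(\R)$ is even, and $0<c_-\le V''\le c_+<\infty$.
\item $U$ is even and convex, $U(0)=0<U(t)$ for $t\neq0$, and $U(t)\le C(1+|t|^p)$ for some integer $p\ge2$.
\end{itemize}
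In particular $U$ may be non-differentiable, and every $\ell_q$-sphere with $1\le q<\infty$ is allowed. There are three main results. Theorem~\ref{thm:states} gives the infinite volume Gibbs state for all $(\rho,h)$ and exhibits a phase transition at a density $\rho_c$. Theorem~\ref{thm:exponents} gives the critical exponents, and for $d=3$ the amplitudes and the equation of state. Theorem~\ref{thm:scaling} gives the critical scaling limit for $d=3$.

When $U$ and $V$ are both quadratic, \eqref{eq:model} is the spherical model \cite{BK}. It is one of the few three-dimensional models whose exponents are known exactly and differ from the mean-field values \cite{Joyce}. Its solution rests on the fact that the grand canonical measure is Gaussian. Koskinen \cite{Kos} replaced the sphere by the orthoplex, $U(t)=|t|$, and classified the limiting states for mean-field interactions. There the grand canonical measure is a product measure. On the lattice, a non-quadratic $U$ or $V$ destroys both structures. We show that the critical behaviour survives nevertheless. In three dimensions the model enters the critical asymptotics only through $\rho_c$ and two positive constants.

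Let us describe the methods. The grand canonical measure is log-concave, but for $U(t)=|t|$ its Hessian contains no mass term. We first prove that a small chemical potential $\mu$ still produces a mass of order $\sqrt\mu$ in a Brascamp--Lieb inequality (Lemma~\ref{lem:BL}). Repeated use of this inequality shows that, near the critical point in $d=3$, the fluctuations of $N$ are those of a quadratic form in the long wavelength modes. The law of these modes is found by homogenization. A coupling of tori of different sizes locates the critical window to the precision $o(1/L)$. Finally, the delta function is restored by log-concavity of $r\mapsto\int_{N\le r}e^{-H+hM}$, which takes the place of a local limit theorem. The idea of using concavity of a partition function to strengthen a mode of convergence is taken from \cite{Kos}.

The closest earlier works are the following. The local limit of the spherical model was obtained by Lukkarinen \cite{Luk} at low temperature, for complex spins and general quadratic energies, and by Aru and Korzhenkova \cite{AK} at all temperatures. Its finite size scaling is classical in physics \cite{Brezin}. Non-quadratic constraints are treated for mean-field interactions in \cite{Kos} and by Dey and Kim \cite{DK}. The exponents found here are those predicted by Fisher's rule for constrained systems \cite{Fisher}, applied to a Gaussian critical point. For the unconstrained massless field, the Gibbs states were studied by Funaki and Spohn \cite{FS}, whose dynamical coupling we localize. Its Gaussian scaling limit is due to Naddaf and Spencer \cite{NS}, see also \cite{GOS}, and our homogenization argument adapts their approach to the presence of the potential $\mu U$. Deuschel and Rodriguez \cite{DR} proved that the square of the massless field converges to a Wick square in $d=3$. To our knowledge, all three theorems are new whenever $U$ or $V$ is not quadratic. We do not treat $d\le2$, and for $d\ge4$ we determine the susceptibility only up to constants.

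\subsection{Reading guide}

Section~\ref{sec:heur} fixes notation and explains the results formally. Section~\ref{sec:main} contains the theorems, the lemmas on which they rest, and the short proofs. The remaining proofs are in Section~\ref{sec:proofs}, where each subsection uses only the preceding ones.

\section{Heuristics}\label{sec:heur}

A function is local if it depends on the spins in a fixed finite subset of $\Z^d$, which we view as a subset of $\Lambda$ for large $L$. Convergence of measures means convergence of the expectations of bounded continuous local functions. We write $f_x(\phi):=f(\phi_{x+\cdot})$ for translates and $\partial_x:=\partial/\partial\phi_x$, and we put
\[
\av_Rf:=R^{-d}\sum_{x\in[0,R)^d}f_x,\qquad \bar\phi:=M/n,\qquad \psi:=\phi-\bar\phi,\qquad \hat\phi(k):=n^{-1/2}\sum_xe^{-ik\cdot x}\phi_x,
\]
where $k\in(2\pi/L)\Z^d\cap(-\pi,\pi]^d$.

Let $h=0$, and replace the delta function by $e^{-\mu N}$. The chemical potential $\mu$ must be positive. As $\mu\downarrow0$, the measure should approach the massless state $\eta_*$ of the energy $H$, which has finite variance because $d\ge3$. Put
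\begin{equation}\label{eq:u}
u(s):=\eta_*[U(\phi_0+s)],\qquad \rho_c:=u(0),\qquad b:=u''(0).
\end{equation}
Densities above $\rho_c$ cannot be reached by any $\mu>0$. However, adding a constant $s$ to the field costs no energy and raises the density to $u(s)$. For $\rho>\rho_c$ we therefore expect $\eta_*$ shifted by a solution of $u(s)=\rho$.

Near $\rho_c$ the long wavelength modes are small and vary slowly. To the remaining modes they look like a constant shift $s$, so that $U(\phi_x)$ may be replaced by $u(s)\approx\rho_c+\frac b2s^2$. Similarly $V$ may be replaced by a quadratic energy with an effective stiffness $\bar a$. The modes then have variances $(\bar a|k|^2+b\mu)^{-1}$, and for $d=3$
\begin{equation}\label{eq:formal}
\rho_c-\rho\approx\frac b2\int_{\R^3}\frac{dk}{(2\pi)^3}\Big(\frac1{\bar a|k|^2}-\frac1{\bar a|k|^2+b\mu}\Big)=\frac1{8\pi}\Big(\frac b{\bar a}\Big)^{3/2}\sqrt\mu .
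\end{equation}
The correlation length $\sqrt{\bar a/(b\mu)}$ is thus of order $(\rho_c-\rho)^{-1}$. When it is comparable to $L$, the constraint acts on the lowest modes as a condition on their sum of squares, and the field is no longer Gaussian.

These replacements need justification, since $U$ need not have a Taylor expansion and the errors must be smaller than $\sqrt\mu$. We will justify them for the derivative of the density in $\mu$, which is a variance, and then integrate.

\section{Main results}\label{sec:main}

\subsection{Grand canonical states and the infinite volume Gibbs states}

We begin by giving a meaning to \eqref{eq:model}. For $r>0$ let $F_L(r)[f]:=\int_{N\le r}fe^{-H+hM}d\phi$. For a unit vector $\theta\in\R^\Lambda$, let $t=t(\theta)$ be the unique positive solution of $N(t\theta)=r$. For continuous $f$, polar coordinates show that the right derivative of $F_L(r)[f]$ is
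\begin{equation}\label{eq:polar}
Z_L(r)[f]:=\partial_r^+F_L(r)[f]=\int_{S^{n-1}}d\theta\ \frac{t^{n-1}}{\partial_t^+N(t\theta)}\,\big(fe^{-H+hM}\big)(t\theta).
\end{equation}
Convexity gives $t\,\partial_t^+N(t\theta)\ge r$, so this is a finite measure on $\{N=r\}$.

\begin{definition}
The finite volume Gibbs state is $\nu_L(\rho,h):=Z_L(\rho n)/Z_L(\rho n)[1]$.
\end{definition}

In the auxiliary grand canonical measures it is convenient to regularize $U$. Let $\delta_L:=n^{-p-2}$. Let $U_L$ be $\delta_Lt^2$ plus the convolution of $U$ with a smooth even probability density supported in $[-\delta_L,\delta_L]$. Then
\begin{equation}\label{eq:reg}
0\le U_L(t)-U(t)\le C\delta_L(1+|t|^p),\qquad |U_L'(t)|\le C(1+|t|^p),\qquad U_L''\ge\delta_L .
\end{equation}
Put $\sigma_\infty:=\lim_{t\to\infty}U(t)/t\in(0,\infty]$. For $\mu>0$ and $|\sigma|<\sigma_\infty$ define
\[
W(t):=U_L(t)-\sigma t,\qquad X:=\sum_xW(\phi_x),\qquad\cH:=H+\mu X,\qquad\eta_L(\mu,\sigma):=\mathcal Z^{-1}e^{-\cH}d\phi .
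\]
The external field is $h=\mu\sigma$. Parameters are called \emph{admissible} if
\[
\vartheta L^{-2}\le\mu\le\mu_+,\qquad|\sigma|\le\sigma_+,
\]
where $\vartheta>0$, $\mu_+<\infty$ and $\sigma_+<\sigma_\infty$ are arbitrary but fixed. Constants $c,C$ and error terms are uniform over admissible parameters and large $L$. Unless stated otherwise, $\E$, $\Var$ and the norms $\|\cdot\|_q$ refer to $\eta_L=\eta_L(\mu,\sigma)$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $\ell^2(\Lambda)$.

\begin{lemma}\label{lem:limit}
Let $L\to\infty$ along admissible parameters converging to $(\mu,\sigma)$, where $\mu\ge0$. Then $\eta_L$ converges, with all moments, to a translation invariant ergodic measure $\eta(\mu,\sigma)$. It is a Gibbs measure for $H+\mu\sum_x(U(\phi_x)-\sigma\phi_x)$ and depends continuously on $(\mu,\sigma)$.

The state $\eta_*:=\eta(0,0)$ is even and does not depend on $U$. The function $u$ in \eqref{eq:u} is even and $C^2$, with $u''>0$. If $\eta_*^s$ denotes the law of $\phi+s$ under $\eta_*$, then $\eta(0,\sigma)=\eta_*^s$ with $u'(s)=\sigma$.
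\end{lemma}

We write $\rho(\mu,\sigma):=\eta(\mu,\sigma)[U(\phi_0)]$, $m(\mu,\sigma):=\eta(\mu,\sigma)[\phi_0]$ and $b(\sigma):=u''(m(0,\sigma))$, so that $b=b(0)$. The next lemma matches the parameters of the two ensembles.

\begin{lemma}\label{lem:match}
For fixed $h$, the map $\mu\mapsto\rho(\mu,h/\mu)$ is a decreasing bijection from $(|h|/\sigma_\infty,\infty)$ onto $(0,\infty)$ if $h\ne0$, and onto $(0,\rho_c)$ if $h=0$. Denote its inverse by $\mu(\rho,h)$. If $h$ is bounded and $\rho$ stays in a compact subset of $(0,\infty)$, then $\mu(\rho,h)$ is bounded and $h/\mu(\rho,h)$ stays in a compact subset of $(-\sigma_\infty,\sigma_\infty)$.
\end{lemma}

\begin{theorem}\label{thm:states}
Let $d\ge3$, $\rho>0$ and $h\in\R$.
\begin{enumerate}
\item[(i)] If $h\ne0$ or $\rho<\rho_c$, then $\lim_{L\to\infty}\nu_L(\rho,h)=\eta(\mu,h/\mu)$, where $\mu=\mu(\rho,h)$.
\item[(ii)] If $h=0$ and $\rho\ge\rho_c$, then $\lim_{L\to\infty}\nu_L(\rho,0)=\frac12\eta_*^{m_*}+\frac12\eta_*^{-m_*}$, where $m_*\ge0$ solves $u(m_*)=\rho$.
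\end{enumerate}
\end{theorem}

The lemmas are proved in Section~\ref{sec:coupling} and the theorem in Section~\ref{sec:ensembles}.

\subsection{Critical exponents and the equation of state}

Let $G:=(-\Delta+\mu)^{-1}$, where $\Delta$ is the lattice Laplacian. Its kernel is nonnegative and its symbol satisfies $\hat G(k)\asymp(|k|^2+\mu)^{-1}$. We have $n^{-1}\sum_k\hat G(k)\le C$ and
\[
c\le\B:=\frac1n\sum_k\hat G(k)^2\le C\begin{cases}\mu^{-1/2},&d=3,\\ \ln(2+1/\mu),&d=4,\\1,&d\ge5.\end{cases}
\]
For a local function $f$ put $S_f(k):=n^{-1}\Var(\sum_xe^{ik\cdot x}f_x)$, and write $S:=S_{\phi_0}$. The following lemma says that $W'(\phi_x)$ is linear in the field at long wavelengths.

\begin{lemma}\label{lem:linear}
Let $b_L:=\E W''(\phi_0)$ and $f^*:=W'(\phi_0)-b_L\phi_0$. Then $b_L\le C$ and
\[
S(k)\le C\hat G(k),\qquad S_{f^*}(k)\le C\B,\qquad\Var X\le Cn\B .
\]
\end{lemma}

The effective stiffness is given by the variational formula for the massless field \cite{NS,GOS}. For $\alpha\in\R^d$ let
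\begin{equation}\label{eq:J}
J_\alpha(\chi):=\eta_*\Big[\sum_y(\partial_y\chi)^2+\sum_{j=1}^dV''(\nabla_j\phi_0)(\alpha_j+\chi_{e_j}-\chi)^2\Big].
\end{equation}
The infimum of $J_\alpha$ over smooth compactly supported functions $\chi$ of finitely many spins is a quadratic form in $\alpha$. By lattice symmetry it equals $\bar a|\alpha|^2$ for a constant $\bar a$. Jensen's inequality and the choice $\chi=0$ give $c_-\le\bar a\le c_+$.

\begin{lemma}\label{lem:hom}
As $|k|^2+\mu\to0$, we have $S(k)\,(\bar a|k|^2+b(\sigma)\mu)\to1$.
\end{lemma}

These two lemmas lead to the rigorous form of \eqref{eq:formal}.

\begin{lemma}\label{lem:expand}
Let $\mu\downarrow0$. If $d=3$, then uniformly in $|\sigma|\le\sigma_+$, and with $m=m(\mu,\sigma)$,
\[
u(m)-\rho(\mu,\sigma)=\frac{1+o(1)}{8\pi}\Big(\frac{b(\sigma)}{\bar a}\Big)^{3/2}\sqrt\mu,\qquad u'(m)=(1+o(1))\,\sigma .
\]
If $d=4$, then $\rho_c-\rho(\mu,0)\asymp\mu\ln(1/\mu)$. If $d\ge5$, then $\rho_c-\rho(\mu,0)\asymp\mu$.
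\end{lemma}

The proofs are in Sections~\ref{sec:local}, \ref{sec:hom} and \ref{sec:eos}. Define the reduced density $\tau:=2(\rho-\rho_c)/b$. For the limiting state in Theorem~\ref{thm:states}(i), let $m$ be the magnetization and let $\hat C(k):=\sum_xe^{ik\cdot x}\Cov(\phi_0,\phi_x)$. Thus $\hat C(0)$ is the susceptibility.

\begin{theorem}\label{thm:exponents}
In every dimension $d\ge3$, we have $m_*\sim\sqrt\tau$ as $\tau\downarrow0$. Moreover, the following hold.
\begin{enumerate}
\item[(i)] Let $d=3$ and $h=0$. As $\tau\uparrow0$ and $k\to0$, in any manner,
\[
\hat C(k)\sim\frac1{\bar a(|k|^2+\xi^{-2})},\qquad\text{where }\ \xi:=\frac1{4\pi\bar a|\tau|}.
\]
In particular $\hat C(0)\sim(16\pi^2\bar a^3\tau^2)^{-1}$.
\item[(ii)] Let $d=3$ and $\rho_0\ge\rho_c$. As $(\rho,h)\to(\rho_0,0)$ with $h\neq0$,
\[
u(m)-\rho\sim\frac1{8\pi}\Big(\frac{u''(m)}{\bar a}\Big)^{3/2}\sqrt{\frac h{u'(m)}} .
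\]
In particular, at $\rho=\rho_c$ we have $h\sim16\pi^2\bar a^3m^5$.
\item[(iii)] Let $h=0$ and $\tau\uparrow0$. Then $\hat C(0)\asymp|\tau|^{-1}\ln(1/|\tau|)$ if $d=4$, and $\hat C(0)\asymp|\tau|^{-1}$ if $d\ge5$.
\end{enumerate}
\end{theorem}

For $d=3$ these are the exponents listed in the abstract, with the correlation length $\xi$ read off from the shape of $\hat C$ near $k=0$.

\begin{proof}
The asymptotics of $m_*$ follow from $u(s)=\rho_c+\frac b2s^2+o(s^2)$.

Fix $\mu>0$. By Lemma~\ref{lem:limit}, the measures $n^{-1}\sum_kS(k)\delta_k$ converge weakly to the spectral measure of $\eta(\mu,\sigma)$. By Lemma~\ref{lem:linear} the limit has a bounded density. The mixed second derivatives of $\cH$ are nonpositive, so the covariances are nonnegative by the FKG inequality \cite{FKG}. Taking Fej\'er means at $k=0$ shows that they are summable. Hence the density is the continuous function $\hat C$, and $\hat C$ inherits the asymptotics of Lemma~\ref{lem:hom}. If $h=0$ and $\rho\uparrow\rho_c$, then $\mu\downarrow0$ by Lemma~\ref{lem:match}. Now Lemma~\ref{lem:expand} gives (iii), and for $d=3$ it gives $b\mu\sim\bar a\xi^{-2}$, which is (i).

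In (ii), Lemma~\ref{lem:match} shows that $(\mu,\sigma)$ stays in a compact set. A limit point has $\mu\sigma=0$. If it had $\mu>0$, then $\rho_0=\rho(\mu,0)<\rho_c$. Hence $\mu\to0$, and Lemma~\ref{lem:expand} applies with $\mu=h/\sigma\sim h/u'(m)$ and $b(\sigma)\sim u''(m)$.
\end{proof}

\begin{example}
The lattice orthoplicial model at inverse temperature $\beta$ has $V(t)=\beta t^2/2$, $U(t)=|t|$ and $\rho=1$. Let $g:=(-\Delta_{\Z^d})^{-1}(0,0)$. The state $\eta_*$ does not depend on $U$, so we may compute it with a quadratic $U$. It is the Gaussian free field with variance $g/\beta$. The model is therefore ordered exactly when
\[
\beta>\beta_c:=2g/\pi,
\]
and then $m_*$ solves $\E|m_*+\sqrt{g/\beta}\,Y|=1$ for a standard normal $Y$. Multiplying the field by $\sqrt\beta$ gives $V(t)=t^2/2$ and $\rho=\sqrt\beta$, with $\bar a=1$ and $b=\sqrt{2/(\pi g)}$. Hence $\tau\sim\frac\pi2(\beta-\beta_c)$, and in three dimensions $\xi\sim(2\pi^2(\beta_c-\beta))^{-1}$.
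\end{example}

\subsection{The critical scaling limit in three dimensions}

Let $d=3$ and $h=0$. The Fourier coefficients of the rescaled field $\sqrt{\bar aL}\,\phi_{Lx}$ on the unit torus are
\[
\Phi_L(z):=\sqrt{\bar a}\,L^{-1}\hat\phi(2\pi z/L),\qquad z\in\Z^3 .
\]
Let $(\Phi(z))_{z\in\Z^3}$ be the Fourier coefficients of the real centred Gaussian field with covariance $(1-\Delta)^{-1}$ on the unit torus. Thus $\E|\Phi(z)|^2=c_z:=(1+4\pi^2|z|^2)^{-1}$. Its integrated Wick square, with the counterterm of the massless field on $\R^3$, is
\[
\Q:=c_*+\sum_{z\in\Z^3}\big(|\Phi(z)|^2-c_z\big),\qquad c_*:=-\frac1{4\pi}+\sum_{y\in\Z^3\setminus\{0\}}\frac{e^{-|y|}}{4\pi|y|}.
\]
The series converges in $L^2$.

For a finite symmetric set $\Gamma\subset\Z^3$, write $\Q=\Q_\Gamma+\Q_\Gamma'$, where $\Q_\Gamma'$ is the sum over $z\notin\Gamma$. The variable $\Q'_\Gamma$ has an integrable characteristic function, and hence a bounded continuous density $g_\Gamma$. It is unbounded below because $\sum c_z=\infty$. Since $\Phi(0)^2$ has a positive density on $(0,\infty)$, the density of $\Q$ is positive everywhere. We can therefore define, for every $t\in\R$, the conditional law $\mathsf P_t$ of $\Phi$ given $\Q=t$ by
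\[
\mathsf P_t[f]:=\frac{\E[f\,g_\Gamma(t-\Q_\Gamma)]}{\E[g_\Gamma(t-\Q_\Gamma)]},\qquad f=f\big((\Phi(z))_{z\in\Gamma}\big).
\]

\begin{lemma}\label{lem:joint}
Under $\eta_L(\mu_L,0)$ with $\mu_L:=\bar a/(bL^2)$, the pair $\big(\Phi_L,\frac{2\bar a}{bL^2}(N-\rho_cn)\big)$ converges to $(\Phi,\Q)$ in finite-dimensional distributions.
\end{lemma}

This is proved in Section~\ref{sec:window}. Log-concavity now allows us to condition on the exact value of $N$.

\begin{theorem}\label{thm:scaling}
Let $d=3$, and suppose that $2\bar aL(\rho_L-\rho_c)/b\to t\in\R$. Then under $\nu_L(\rho_L,0)$ the field $\Phi_L$ converges to $\mathsf P_t$ in finite-dimensional distributions. In particular, at $\rho=\rho_c$ the limit is $\mathsf P_0$ for all $U$ and $V$. None of the measures $\mathsf P_t$ is Gaussian.
\end{theorem}

\begin{proof}
Let $r_L(t):=\rho_cn+bL^2t/(2\bar a)$. Let $f$ be the constant $1$ or a translate of $\exp(-\sum_{z\in\Gamma}|\Phi(z)|^2)$. With $\mathcal Z$ the partition function of $\eta_L(\mu_L,0)$, put
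\[
K_L^f(t):=\mathcal Z^{-1}\int_{N\le r_L(t)}f(\Phi_L)\,e^{-H-\mu_LN}d\phi .
\]
The integrand is log-concave and the set $\{(\phi,t):N\le r_L(t)\}$ is convex. By Pr\'ekopa's theorem \cite{Pre}, $\ln K_L^f$ is concave.

On the domain of integration $\max_x|\phi_x|\le Cn$, so \eqref{eq:reg} gives $0\le X-N\le C/n$. Lemma~\ref{lem:joint} then gives
\[
K_L^f(t)\to K^f(t):=\E[f\one(\Q\le t)].
\]
The limit is positive and $C^1$, with derivative $\E[fg_\Gamma(t-\Q_\Gamma)]$. Hence $\partial^+K_L^f(t_L)\to(K^f)'(t)$ whenever $t_L\to t$, by \cite[Theorem~24.5]{Rock}. Choose $t_L$ with $r_L(t_L)=\rho_Ln$. By \eqref{eq:polar},
\[
\nu_L(\rho_L,0)[f(\Phi_L)]=\frac{\partial^+K_L^f(t_L)}{\partial^+K_L^1(t_L)}\to\mathsf P_t[f].
\]
Translates of a Gaussian span a dense subspace of the continuous functions vanishing at infinity, so the convergence follows.

Under $\mathsf P_t$, the coefficient $\Phi(0)$ has a density proportional to $e^{-s^2/2}g_{\{0\}}(t-c_*+1-s^2)$. For all $\lambda>0$ we have $\E e^{-\lambda\Q'_{\{0\}}}\le\exp(\lambda^2\sum c_z^2)<\infty$. It follows that $\mathsf P_t[e^{\lambda\Phi(0)^2}]<\infty$ for all $\lambda$, which no Gaussian density satisfies.
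\end{proof}

\section{Intermediate results and proofs}\label{sec:proofs}

Besides Pr\'ekopa's theorem, we use three standard facts.

First, suppose that a probability density on a Euclidean space is $e^{-|x|^2/2}$ times a log-concave function. Then it satisfies the Poincar\'e inequality with constant $1$, and $1$-Lipschitz functions have Gaussian tails around their means, with universal constants \cite{BL,Ledoux}.

Second, an affine function $Y$ of a log-concave random vector satisfies $\|Y\|_4\le C\|Y\|_2$ \cite{Borell}.

Third, we use the Helffer--Sj\"ostrand representation \cite{HS,NS}. For vector fields $v:\R^\Lambda\to\mathbb C^\Lambda$ let
\[
\cE(v):=\E\Big[\sum_{x,y}|\partial_yv_x|^2+\sum_{x,j}V''(\nabla_j\phi_x)|\nabla_jv_x|^2+\mu\sum_xW''(\phi_x)|v_x|^2\Big].
\]
For $F\in H^1(\eta_L)$ we have
\begin{equation}\label{eq:HS}
\Var F=\max_v\big\{2\operatorname{Re}\E\langle\partial F,v\rangle-\cE(v)\big\}.
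\end{equation}
The unique maximizer $v^F$ is linear in $F$. It satisfies $\cE(v^F)=\Var F$ and $\Cov(F,F')=\E\langle v^F,\partial F'\rangle$.

We also integrate by parts freely, $\E[\partial_xF]=\E[F\partial_x\cH]$. Since $\sum_x\partial_xH=0$, this gives
\begin{equation}\label{eq:ward}
\E W'(\phi_0)=0,\qquad\mu\Cov\Big(\sum_xW'(\phi_x),F\Big)=\sum_x\E\,\partial_xF .
\end{equation}

\subsection{Concentration and a massive Brascamp--Lieb inequality}

\begin{lemma}\label{lem:conc}
Let $P$ be a translation invariant probability measure on $\{\sum_x\psi_x=0\}$ whose density is $e^{-H}$ times a log-concave function. If $F$ depends on the spins in a cube of side $R\le L$ and $|\partial_xF|\le KR^{-d}$, then
\[
P(|F-P[F]|>t)\le2\exp(-ct^2R^{d-2}/K^2),
\]
where $c$ depends only on $d$ and $V$. In particular $\psi_0$ is centred and uniformly sub-Gaussian. If $f$ is a Lipschitz local function of $\nabla\psi$, then $P(|\av_Lf-P[f]|>t)\le2e^{-c_ft^2n}$.
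\end{lemma}

\begin{proof}
The function $H-\frac{c_-}2\|\nabla\psi\|^2$ is convex, so it suffices to bound Lipschitz constants for the norm $\|\nabla\psi\|$. For functions of mean zero, the Sobolev inequality gives $\|\psi\|_{\ell^{2d/(d-2)}}\le C\|\nabla\psi\|$. By H\"older's inequality, the Lipschitz constant of $F$ is then at most $CKR^{1-d/2}$. That of $\av_Lf$ is at most $C_fn^{-1/2}$.
\end{proof}

The lemma applies to the law of $\psi$ under $\eta_L$ conditioned on $\bar\phi$. By Pr\'ekopa's theorem it also applies to the unconditioned law.

\begin{lemma}\label{lem:zero}
There is a constant $s_1$ such that $\eta_L(|\bar\phi|>s_1+t)\le2e^{-c\mu nt}$ for $t\ge0$. Consequently all moments of $\phi_0$ are uniformly bounded.
\end{lemma}

\begin{proof}
The density $\pi$ of $\bar\phi$ satisfies $(\ln\pi)'(s)=-\mu n\,\E[W'(s+\psi_0)\mid\bar\phi=s]$. Since $\sigma_+<\sigma_\infty$, we have $W'\ge c$ on a fixed half-line. For $s\ge0$ we also have $W'(s+\psi_0)\ge-C(1+|\psi_0|^p)$. By Lemma~\ref{lem:conc}, the conditional expectation is at least $c/2$ for $s\ge s_1$. Thus $\pi(s+t)\le e^{-c\mu nt/2}\pi(s)$, and we integrate over $s\ge s_1$. Negative $s$ is treated in the same way.
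\end{proof}

The next lemma extracts a mass from the potential $\mu W$. The potential has curvature only near some of the spin values, but the spins taking such values are dense at all large scales.

\begin{lemma}\label{lem:BL}
There is a function $\omega\ge1$ of the field such that $\|\omega-1\|_2\le C\mu$ and, for all $v$,
\begin{equation}\label{eq:weight}
\mu\,\E\sum_x|v_x|^2/\omega_x\le C\cE(v).
\end{equation}
Moreover,
\begin{equation}\label{eq:BL}
\Var F\le C\,\E\langle\partial F,G\partial F\rangle+C\sum_x\|\partial_xF\|_4^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $q:=\prod_{|y|\le1}\min\{1,(K+1-|\phi_y|)_+\}$. By Lemma~\ref{lem:conc}, we can fix $K\ge1$ so that $\E[q\mid\bar\phi=s]\ge\frac12$ for $|s|\le s_1+1$. Since $\mu n\ge\vartheta L$, the two preceding lemmas give
\begin{equation}\label{eq:bad}
\eta_L(\av_Rq<\tfrac14)\le Ce^{-cR},\qquad R\le L .
\end{equation}
Put $I:=[-K-1,K+1]$. Since $\int_IW''\ge c$, every function $v$ of one variable satisfies
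\[
\sup_I|v|^2\le C\int_I\big(|v'|^2+W''|v|^2\big).
\]
If the neighbours of $x$ have spins in $I$, then the conditional density of $\phi_x$ varies on $I$ by at most a constant factor. Hence $\E q_x|v_x|^2\le C\E[|\partial_xv_x|^2+W''(\phi_x)|v_x|^2]$, and so
\begin{equation}\label{eq:trap}
\mu\,\E\sum_xq_x|v_x|^2\le C\cE(v).
\end{equation}

Let $\ell:=\min\{\lceil\mu^{-1/2}\rceil,L\}$, so that $\ell\asymp\mu^{-1/2}$. Let $R_x$ be the smallest $R\in\{\ell,2\ell,4\ell,\dots\}$ with $R\le L$ and $(\av_Rq)_x\ge\frac14$, and put $\omega_x:=(R_x/\ell)^3$. If there is no such $R$, put $\omega_x:=1/\delta_L$. By \eqref{eq:bad}, $\|\omega-1\|_2^2\le Ce^{-c\ell}\le C\mu^2$.

Sites with no such $R$ contribute at most $\cE(v)$ to \eqref{eq:weight}, because $W''\ge\delta_L$. If $R_x=R$, then
\[
|v_x|^2\le8R^{-d}\sum_{y\in x+[0,R)^d}\big(|v_x-v_y|^2+q_y|v_y|^2\big).
\]
Summing over $x$ gives $\sum_{x:R_x=R}|v_x|^2\le CR^2\|\nabla v\|^2+C\sum_xq_x|v_x|^2$. Multiply by $\mu(\ell/R)^3$, sum over $R$, and use \eqref{eq:trap}. This proves \eqref{eq:weight}.

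For \eqref{eq:BL}, let $g:=G\partial F$. Then $\langle\partial F,v\rangle=\langle\nabla g,\nabla v\rangle+\mu\langle g,v\rangle$. By \eqref{eq:HS}, \eqref{eq:weight} and the Cauchy--Schwarz inequality,
\[
\Var F\le C\,\E\Big[\|\nabla g\|^2+\mu\sum_x\omega_x|g_x|^2\Big]\le C\,\E\langle\partial F,G\partial F\rangle+C\mu\|\omega-1\|_2\sum_x\|g_x\|_4^2 .
\]
The kernel of $G$ has total mass $1/\mu$, so $\sum_x\|g_x\|_4^2\le\mu^{-2}\sum_x\|\partial_xF\|_4^2$.
\end{proof}

\subsection{Linearization of local observables}\label{sec:local}

We first remove the derivative from \eqref{eq:BL}.

\begin{lemma}\label{lem:rough}
Let $f$ be a measurable function of polynomial growth of the spins in a fixed finite set $I$, with $\|f\|_4\le K$. Then for all $a\in\mathbb C^\Lambda$,
\[
\Var\Big(\sum_xa_xf_x\Big)\le C_IK^2\langle|a|,G|a|\rangle .
\]
The right side is at most $C_IK^2R^{2-d}$ if $a$ is supported in a cube of side $R\le L$ and $|a_x|\le R^{-d}$.
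\end{lemma}

\begin{proof}
Let $\tilde f:=\E[f\mid\phi_{I^c}]$. Translates of $f-\tilde f$ at distance larger than a constant are orthogonal. They therefore contribute at most $C_IK^2\|a\|^2$.

The function $\tilde f$ depends on the spins in the outer boundary of $I$, and
\begin{equation}\label{eq:smooth}
\partial_y\tilde f=-\Cov(f,\partial_yH\mid\phi_{I^c}).
\end{equation}
The conditional law is uniformly log-concave and $\partial_yH$ is Lipschitz. By the Poincar\'e inequality, $|\partial_y\tilde f|^2\le C_I\E[|f|^2\mid\phi_{I^c}]$, so $\|\partial_y\tilde f\|_4\le C_IK$. Apply \eqref{eq:BL} to $\sum_xa_x\tilde f_x$, and use that the kernel of $G$ is nonnegative. This gives the bound $C_IK^2(\langle|a|,G|a|\rangle+\|a\|^2)$. Finally, $\|a\|^2\le C\langle|a|,G|a|\rangle$ because $\hat G\ge c$.

For the last claim, the mode $k=0$ contributes at most $1/(\mu n)\le CL^{2-d}$. The other modes are bounded by the Sobolev inequality, as in Lemma~\ref{lem:conc}.
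\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
We have $b_L=\E[W'(\phi_0)\partial_0\cH]\le C$. The bound on $S$ is immediate from \eqref{eq:BL}.

Write $f=f^*$, and define $\tilde f$ as above with $I=\{0\}$. Then $S_{f-\tilde f}\le C$. For a neighbour $y$ of $0$, put $g^y:=\partial_y\tilde f$. The only term of $\partial_yH$ which depends on $\phi_0$ is $V'(\phi_y-\phi_0)$, and these terms sum to $-\partial_0H$. By \eqref{eq:smooth} and the choice of $b_L$,
\[
\sum_y\E g^y=\E[(f-\tilde f)\partial_0H]=\E[\partial_0f]-\mu\E[(f-\tilde f)W'(\phi_0)]=O(\mu).
\]
We apply \eqref{eq:BL} to $F:=\sum_xe^{ik\cdot x}\tilde f_x$, for which
\[
\partial_xF=\sum_ye^{ik\cdot(x-y)}g^y_{x-y}.
\]
The expectation of $\partial_xF$ is $e^{ik\cdot x}$ times a number of size $O(\mu+|k|)$. It contributes at most $Cn(\mu+|k|)^2\hat G(k)\le Cn$.

For the centred part, fix $y$ and let $g:=g^y-\E g^y$. Write $G=\int_0^\infty e^{-\mu t}p_t\,dt$, where $p_t\ge0$ is the heat kernel. Lemma~\ref{lem:rough}, applied with $|a|$ a translate of $p_{t/2}$, gives
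\[
\E\big\langle e^{ik\cdot}g,G\,e^{ik\cdot}g\big\rangle=\int_0^\infty e^{-\mu t}\,\E\big\|p_{t/2}*(e^{ik\cdot}g)\big\|^2dt\le Cn\int_0^\infty e^{-\mu t}\langle p_{t/2},Gp_{t/2}\rangle\,dt=Cn\B .
\]
Hence $S_{f^*}\le C\B$. It follows that
\begin{equation}\label{eq:SW}
S_{W'(\phi_0)}(k)\le C\hat G(k)+C\B .
\end{equation}
Since $\partial_xX=W'(\phi_x)$ is centred by \eqref{eq:ward}, the inequality \eqref{eq:BL} gives
\[
\Var X\le C\sum_k\hat G(k)S_{W'(\phi_0)}(k)+Cn\le Cn\B .\qedhere
\]
\end{proof}

\subsection{Coupling and the grand canonical states}\label{sec:coupling}

Let $B_r:=\{x\in\Z^d:|x|_\infty\le r\}$.

\begin{lemma}\label{lem:couple}
Let $\eta^1,\eta^2$ be grand canonical measures with admissible parameters on tori of sides $L_1\le L_2$, possibly with different functions $U$. Suppose that their potentials satisfy $|\mu_1W_1(t)-\mu_2W_2(t)|\le\varepsilon(1+|t|^p)$. Then there is a coupling $(\phi^1,\phi^2)$ such that $\varphi:=\phi^1-\phi^2$ satisfies
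\[
D(r):=\E\sum_{x\in B_r}\sum_j(\nabla_j\varphi_x)^2\le\frac C{s^2}\,\E\sum_{x\in B_{r+s}}\varphi_x^2+C\varepsilon(r+s)^d+CL_1^{-d}
\]
for all integers $r\ge0$ and $s\ge3$ with $r+s\le L_1/3$.
\end{lemma}

\begin{proof}
Run the two stationary Langevin dynamics $d\phi^i_x=-\partial_x\cH_i\,dt+\sqrt2\,d\mathrm B^i_x$, with the same Brownian motions at the sites of $B_{L_1/3}$. Let $0\le\zeta\le1$ equal $1$ on $B_{r+1}$, vanish outside $B_{r+s-1}$, and satisfy $|\nabla\zeta|\le C/s$. Then
\[
-\frac12\frac d{dt}\|\zeta\varphi\|^2=\sum_{x,j}a_{x,j}\nabla_j(\zeta^2\varphi)_x\nabla_j\varphi_x+\sum_x\zeta_x^2\varphi_x\big(\mu_1W_1'(\phi^1_x)-\mu_2W_2'(\phi^2_x)\big),
\]
where $a_{x,j}\in[c_-,c_+]$ is a difference quotient of $V'$. In the first sum we use the identity
\[
\nabla_j(\zeta^2\varphi)_x\nabla_j\varphi_x=(\nabla_j(\zeta\varphi)_x)^2-(\nabla_j\zeta_x)^2\varphi_x\varphi_{x+e_j}.
\]
In the second sum, convexity gives
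\[
W_1'(\phi^1_x)\varphi_x\ge W_1(\phi_x^1)-W_1(\phi_x^2),\qquad W_2'(\phi^2_x)\varphi_x\le W_2(\phi_x^1)-W_2(\phi_x^2).
\]
So each of its terms has expectation at least $-C\varepsilon$. Now average over $t\in[0,L_1^{2d}]$, and note that $\E\|\zeta\varphi\|^2\le CL_1^d$ at all times. The law of the pair at a uniformly chosen time is the required coupling.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:limit}]
Lemma~\ref{lem:zero} gives tightness and uniform integrability. The conditional laws in finite sets converge locally uniformly in the boundary values. Hence every limit point $\eta$ is a translation invariant Gibbs measure, and its finite marginals have positive densities. By Lemma~\ref{lem:rough}, the variance of $\av_Rf$ under $\eta$ is $O(R^{2-d})$ for bounded continuous local $f$ and for $f=\phi_0$. In particular $\eta$ is ergodic.

Consider two limit points of sequences for which the potentials $\mu W$ have the same limit. Lemma~\ref{lem:couple} with $r=s=R$ gives $R^{-d}D(R)\le CR^{-2}+o(1)$. By translation invariance, the expectations of a Lipschitz local function of $\nabla\phi$ under the two limit points differ by $O(1/R)$. So the laws of $\nabla\phi$ agree. With $m:=\eta[\phi_0]$ we have $\phi_x-m=\lim_{R}(\phi_x-\av_R\phi_0)$ in $L^2$. Hence the laws of $\phi-m$ agree as well. When $\mu=0$, this common law depends on neither $\sigma$ nor $U$.

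By \eqref{eq:ward} and convexity, $\E W(\phi_0+s)\ge\E W(\phi_0)$ for all $s$. In the limit, $m$ minimizes the function $s\mapsto\eta[U(\phi_0-m+s)]-\sigma s$. This function is strictly convex, since $\phi_0$ has a positive density and $U$ is not affine. This determines $m$, proves convergence, and gives
\begin{equation}\label{eq:sigma}
\eta(\mu,\sigma)[U'(\phi_0)]=\sigma .
\end{equation}
It also identifies $\eta(0,\sigma)$. Continuity in $(\mu,\sigma)$ follows by a diagonal argument, because the convergence holds along all admissible sequences.

Finally, let $\pi$ be the density of $\phi_0$ under $\eta_*$. Differentiating the one-site conditional density gives
\[
u''(s)=\eta_*[U'(\phi_0+s)\,\partial_0H]=\int\pi(t-s)\,dU'(t)>0,
\]
and the middle expression is continuous in $s$.
\end{proof}

We have $b_L=\E[W'(\phi_0)\partial_0H]+O(\mu)$, and $U_L'\to U'$ continuously at every point where $U$ is differentiable. The last display therefore shows that
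\begin{equation}\label{eq:bL}
b_L-b(\sigma)\to0\qquad\text{as }\mu\to0 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
At fixed $h$, the derivative of $\E\sum_xU_L(\phi_x)$ in $\mu$ is $-\Var\sum_xU_L(\phi_x)$. Condition on the spins outside a set of $cn$ pairwise non-adjacent sites. The remaining spins are then independent, and $U_L(\phi_x)$ has conditional variance at least $c$ when the neighbouring spins are bounded. Hence
\begin{equation}\label{eq:lower}
\Var\sum_xU_L(\phi_x)\ge cn,
\end{equation}
and $\rho=\rho(\mu,h/\mu)$ is strictly decreasing and continuous. For $h=0$ it tends to $\rho_c$ as $\mu\downarrow0$.

Next, $\E[\phi_0\partial_0\cH]=1$ and $\E[\phi_0\partial_0H]=\sum_j\E[\nabla_j\phi_0V'(\nabla_j\phi_0)]\ge0$. Since $tU_L'(t)\ge U_L(t)-U_L(0)$, we get $\mu\rho\le1+|hm|$. Jensen's inequality gives $U(m)\le\rho$, so $|m|\le C(1+\rho)$. Thus $\rho\le C/\mu$ for large $\mu$, uniformly for bounded $h$.

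It remains to show that $|\sigma|$ stays away from $\sigma_\infty$ when $\mu$ and $\rho$ are bounded. In that case $m$ is bounded. By Lemma~\ref{lem:conc}, $\phi_0-m$ is sub-Gaussian with constants depending only on $d$ and $V$. By \eqref{eq:sigma}, $\sigma$ is bounded, which settles the case $\sigma_\infty=\infty$. If $\sigma_\infty<\infty$, then $\mu(U(t)-\sigma t)$ is uniformly Lipschitz. The one-site conditional density then gives each sign of $\phi_0$ a probability at least $c$, and \eqref{eq:sigma} gives $|\sigma|\le(1-c)\sigma_\infty$. In particular, for $h\ne0$ we have $\rho\to\infty$ as $\mu\downarrow|h|/\sigma_\infty$.
\end{proof}

\subsection{Equivalence of ensembles}\label{sec:ensembles}

\begin{proof}[Proof of Theorem~\ref{thm:states}]
By symmetry we may assume that $h\ge0$. Put $r:=\rho n$, $\nu:=\nu_L(\rho,h)$ and $F(\cdot):=F_L(\cdot)[1]$. We compare $\nu$ with the log-concave probability measure $\bar\nu:=F_L(r)/F(r)$ on $\{N\le r\}$. On this set $\max_x|\phi_x|\le Cn$ and $|\bar\phi|\le s_0$, where $s_0>0$ solves $U(s_0)=\rho$.

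\emph{Step 1: from $\nu$ to $\bar\nu$.} Adding the constant $3s_0$ maps $\{N\le r\}$ to a disjoint set of at least the same weight, contained in $\{N\le Cn^{p+1}\}$. Thus $F(Cn^{p+1})\ge2F(r)$. Since $\ln F$ is concave, $Z_L(r)[1]\ge cn^{-p-1}F(r)$.

For $A\subset\{N=r\}$, let $A^+:=\{s\phi:\phi\in A,\ 1-n^{-2}\le s\le1\}$. These contractions move each spin by at most $C/n$, change $hM$ by a bounded amount, and do not increase $H$. By polar coordinates and the bound after \eqref{eq:polar}, $F(r)\bar\nu(A^+)\ge cn^{-2}rZ_L(r)[\one_A]$. Therefore
\begin{equation}\label{eq:thick}
\nu(A)\le Cn^{p+2}\,\bar\nu(A^+).
\end{equation}

\emph{Step 2: from $\bar\nu$ to $\eta_L$.} In case (i), let $\mu_L:=\mu(\rho,h)$, $\sigma:=h/\mu_L$ and $\rho':=\rho$. In case (ii), let $\mu_L:=L^{-2}$, $\sigma:=0$ and $\rho':=\rho_c$. Let $\eta$ be the limit of $\eta_L=\eta_L(\mu_L,\sigma)$, and let $m:=\eta[\phi_0]$. In both cases $\rho'\le\rho$ and $\mu_L(\rho-\rho')\to0$. By Lemma~\ref{lem:rough}, $N/n\to\rho'$ in $\eta_L$-probability. Hence, for every $\varepsilon>0$ and large $L$,
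\[
\tfrac12\mathcal Z\le e^{-\mu_L(\rho'-\varepsilon\rho)n}F((1+\varepsilon)r).
\]
Substitute $\phi=(1+\varepsilon)\phi'$ and use $N(\phi)\ge(1+\varepsilon)N(\phi')$ and $H(\phi)\ge H(\phi')$. This gives $F((1+\varepsilon)r)\le e^{C\varepsilon n}F(r)$. Thus $\mathcal Z\le e^{-\mu_Lr+o(n)}F(r)$, and \eqref{eq:reg} yields
\begin{equation}\label{eq:dom}
\bar\nu\le e^{o(n)}\eta_L .
\end{equation}

\emph{Step 3: concentration.} Fix $\varepsilon>0$, an integer $R$, and a bounded Lipschitz local function $f$ of $\nabla\phi$. We claim that the following hold outside an event whose $\bar\nu$-probability decays faster than any power of $n$:
\begin{enumerate}
\item[(a)] $|\av_Lf-\eta[f]|\le\varepsilon$;
\item[(b)] $|\bar\phi-m|\le\varepsilon$, in case (i);
\item[(c)] $\av_L\psi_0^{2p}\le C$ and $\av_L(\av_R\psi_0)^2\le CR^{2-d}$.
\end{enumerate}
Under $\eta_L$, statement (a) fails with probability at most $e^{-cn}$, by Lemma~\ref{lem:conc}. The same is true of (b) by the exponential Chebyshev inequality. Indeed, tilting by $e^{tM}$ only changes $\sigma$, and $\Var M=nS(0)\le Cn$ for all nearby $\sigma$. So (a) and (b) follow from \eqref{eq:dom}.

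For (c), Lemma~\ref{lem:conc} applies to the law of $\psi$ under $\bar\nu$, by Pr\'ekopa's theorem. It bounds the expectations of the two averages as required. It also shows that $\max_x|\psi_x|\le\ln n$ outside an event of probability $Cne^{-c\ln^2n}$. After truncating the spins at this level, the two averages have partial derivatives at most $C(\ln n)^{2p}/n$. They are therefore concentrated, by Lemma~\ref{lem:conc} on the whole torus.

Statements (a)--(c) are stable under moving each spin by $C/n$. By \eqref{eq:thick}, they hold with $\nu$-probability tending to one.

\emph{Step 4: identification.} Let $f$ be any bounded Lipschitz local function. By (c), replacing $f(\psi)$ with $f(\psi-\av_R\psi_0)$ changes its empirical average by $O(R^{1-d/2})$. The latter function depends only on $\nabla\phi$, so (a) applies to it. Letting $R\to\infty$, we obtain
\[
\av_Lf(\psi+s)\to\eta[f(\phi-m+s)]
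\]
in $\nu$-probability. By equicontinuity this is uniform in $|s|\le s_0$. By the moment bound in (c), it also holds for $f=U(\phi_0)$.

We now take $s=\bar\phi$. In case (i), (b) gives $\av_Lf\to\eta[f]$. In case (ii), the constraint reads $\rho=\av_LU(\phi_0)=u(\bar\phi)+o(1)$, so $|\bar\phi|\to m_*$. The law of $\bar\phi$ is even, so it converges to $\frac12\delta_{m_*}+\frac12\delta_{-m_*}$. Since $\nu[f]=\nu[\av_Lf]$, the theorem follows.
\end{proof}

\subsection{Homogenization}\label{sec:hom}

Apply \eqref{eq:HS} to $F=\sum_xe^{ik\cdot x}\phi_x$. By uniqueness and translation invariance, the maximizer has the form $v_x=e^{ik\cdot x}w_x$ for a single function $w$. For such fields $\cE(v)=n\cE_k(w)$, where
\[
\cE_k(w):=\E\Big[\sum_y|\partial_yw|^2+\sum_jV''(\nabla_j\phi_0)|e^{ik_j}w_{e_j}-w|^2+\mu W''(\phi_0)|w|^2\Big].
\]
Optimizing over multiples of $w$ gives
\begin{equation}\label{eq:bloch}
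\frac1{S(k)}=\min_{\E w=1}\cE_k(w)=:\cE_k(w^k),\qquad v^F_x=S(k)e^{ik\cdot x}w^k_x .
\end{equation}
Moreover, \eqref{eq:weight} becomes
\begin{equation}\label{eq:weightk}
\mu\,\E[|w|^2/\omega]\le C\cE_k(w).
\end{equation}
We prove Lemma~\ref{lem:hom} together with the following statement:
\begin{equation}\label{eq:wconv}
\E|w^k-1|\to0\qquad\text{if }\mu\to0\text{ and }|k|^2=O(\mu).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:hom} and of \eqref{eq:wconv}]
Put $\epsilon^2:=|k|^2+\mu$. It suffices to consider sequences along which $\epsilon\to0$, $k/\epsilon\to\alpha$ and $\sigma\to\sigma_0$. Then $\eta_L$ converges to a shift of $\eta_*$. A shift does not change the infimum of \eqref{eq:J}, so we denote this limit by $\eta_*$ too. We must show that
\[
\epsilon^{-2}\cE_k(w^k)\to\bar a|\alpha|^2+b(\sigma_0)(1-|\alpha|^2).
\]

\emph{Step 1: upper bound.} For $\chi$ as in \eqref{eq:J}, put $w^\chi:=1+i\epsilon(\chi-\E\chi)$. Lemma~\ref{lem:limit} and \eqref{eq:bL} give
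\[
\epsilon^{-2}\cE_k(w^\chi)\to J_\alpha(\chi)+b(\sigma_0)(1-|\alpha|^2).
\]
This proves the upper bound. From now on $w=w^k$, so that $\cE_k(w)\le C\epsilon^2$.

\emph{Step 2: the first two terms of $\cE_k$.} Define
\[
A^y:=\frac{\partial_yw}\epsilon,\qquad Y^j:=\frac{e^{ik_j}w_{e_j}-w}\epsilon,\qquad\chi^R:=\frac1\epsilon\Big(w-R^{-d}\sum_{x\in[0,R)^d}e^{ik\cdot x}w_x\Big).
\]
The sums $\sum_y\|A^y\|_2^2$ and $\sum_j\|Y^j\|_2^2$ are bounded, and $\|\chi^R\|_2\le CR$ by telescoping. Also $\E Y^j\to i\alpha_j$.

A sequence $Z_L$ which is bounded in $L^2(\eta_L)$ has a subsequence with a weak limit $Z\in L^2(\eta_*)$. By this we mean that $\E[Z_Lg]\to\eta_*[Zg]$ for all continuous local $g$ of polynomial growth. This follows from a diagonal argument, the Riesz theorem and the uniform moment bounds. Quadratic forms with bounded, continuous, nonnegative local weights are lower semicontinuous under this convergence, since $|Z|^2\ge2\operatorname{Re}Z\bar g-|g|^2$.

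Pass to weak limits of all $A^y$, $Y^j$ and $\chi^R$, keeping their names. The identity $\E[g\,\partial_y\chi^R]=\E[\chi^R(g\,\partial_y\cH-\partial_yg)]$ for smooth compactly supported $g$ passes to the limit, with $\cH$ replaced by $H$. We take the limiting identity as the definition of a weak derivative under $\eta_*$. Then
\[
\partial_y\chi^R=A^y-R^{-d}\sum_{x\in[0,R)^d}A^{y-x}_x,\qquad\chi^R_{e_j}-\chi^R=Y^j-\av_RY^j .
\]
As $R\to\infty$, the ergodic theorem gives $\av_RY^j\to i\alpha_j$ in $L^2(\eta_*)$. The average in the first formula tends to zero in $\ell^2(\Z^d;L^2(\eta_*))$. Indeed, its norm at $y$ is bounded by an average of translates of the $\ell^2$-sequence $(\|A^y\|_{L^2(\eta_*)})_y$. Taking imaginary parts, we obtain
\[
\liminf\E\Big[\sum_y|A^y|^2+\sum_jV''(\nabla_j\phi_0)|Y^j|^2\Big]\ge\lim_{R\to\infty}J_\alpha(\operatorname{Im}\chi^R)\ge\bar a|\alpha|^2,
\]
where the last inequality is justified by the next step.

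\emph{Step 3: approximation by local functions.} Let $\chi\in L^2(\eta_*)$ be real, with weak derivatives satisfying $\sum_y\eta_*[(\partial_y\chi)^2]<\infty$. We show that $\chi$ and $\partial\chi$ can be approximated in $L^2$ using smooth compactly supported local functions.

For a cube $I$, let $\chi^I:=\eta_*[\chi\mid\phi_I]$. The marginal on $I$ has a positive log-concave density with logarithmic derivatives $-\eta_*[\partial_yH\mid\phi_I]$. Testing against functions of $\phi_I$ shows that, for $y\in I$,
\[
\partial_y\chi^I=\eta_*[\partial_y\chi\mid\phi_I]-\kappa_y,\qquad\kappa_y:=\Cov(\chi,\partial_yH\mid\phi_I).
\]
Consider the conditional law, given $\phi_I$, of the spins on the outer boundary of $I$. Its density is a log-concave function times the factors $e^{-V}$ of the edges joining these sites to $I$. This factorization holds for the joint marginal of $\eta_L$ by Pr\'ekopa's theorem, and log-concavity is preserved under weak limits. The conditional law therefore satisfies the Poincar\'e inequality with constant $1/c_-$. Hence
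\[
\Var\Big(\sum_y\kappa_y\partial_yH\Bigm|\phi_I\Big)\le C\sum_y\kappa_y^2,
\]
with $C$ independent of $I$. Since $\sum_y\kappa_y^2=\Cov(\chi,\sum_y\kappa_y\partial_yH\mid\phi_I)$, we conclude that $\sum_y\kappa_y^2\le C\Var(\chi\mid\phi_I)$. By martingale convergence, $\chi^I\to\chi$ and $\partial\chi^I\to\partial\chi$ in $L^2$ as $I\uparrow\Z^d$. Finally, each $\chi^I$ can be cut off and mollified in $\R^I$.

\emph{Step 4: the third term of $\cE_k$.} If $|\alpha|=1$ there is nothing to prove. Otherwise $\mu\ge c\epsilon^2$, and \eqref{eq:weightk} gives $\E[|w|^2/\omega]\le C$. Let $g:=W'(\phi_0)\partial_0\cH$. This is a local function with bounded moments and mean $b_L$. Integration by parts and the bounds on $A^0$ and $\chi^R$ give
\[
\E[W''(\phi_0)w]=\E[gw]+O(\epsilon)=b_L+\E[wZ]+O(R\epsilon),\qquad Z:=R^{-d}\sum_{x\in[0,R)^d}e^{ik\cdot x}(g-b_L)_{-x}.
\]
By Lemmas~\ref{lem:BL} and \ref{lem:rough},
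\[
|\E[wZ]|^2\le C\,\E[\omega|Z|^2]\le CR^{2-d}+C\mu .
\]
As $R$ is arbitrary, $\E[W''(\phi_0)w]\to b(\sigma_0)$. By the Cauchy--Schwarz inequality,
\[
\E[W''(\phi_0)|w|^2]\ge|\E[W''(\phi_0)w]|^2/b_L\to b(\sigma_0).
\]
Together with Step 2, this proves the lower bound.

\emph{Step 5: proof of \eqref{eq:wconv}.} By minimality, $\cE_k(w^\chi-w)=\cE_k(w^\chi)-\cE_k(w)$. If $\mu\ge c\epsilon^2$, then \eqref{eq:weightk} and $\E\omega\le C$ give
\[
\limsup\,(\E|w^\chi-w|)^2\le C\big(J_\alpha(\chi)-\bar a|\alpha|^2\big).
\]
The right side can be made arbitrarily small, and $w^\chi\to1$ uniformly.
\end{proof}

\subsection{Asymptotics of the density}\label{sec:eos}

Let $\lambda_L(\mu,\sigma):=\E W(\phi_0)$. Its limit as $L\to\infty$ is $\lambda(\mu,\sigma):=\rho(\mu,\sigma)-\sigma m(\mu,\sigma)$. We have $\partial_\mu\E F=-\Cov(X,F)$ whenever $F$ does not depend on $\mu$. The following lemma replaces the constraint function by a quadratic one.

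\begin{lemma}\label{lem:quad}
Let $d=3$, and let $\Gamma$ be a symmetric set of frequencies. Suppose that $0\notin\Gamma$ or $\sigma=0$. Put $Q_\Gamma:=\frac12\sum_{k\in\Gamma}|\hat\phi(k)|^2$. Then as $\mu\to0$, uniformly in $\Gamma$,
\begin{equation}\label{eq:quad}
\frac1n\Var\big(X-b(\sigma)Q_\Gamma\big)\le o(\mu^{-1/2})+\frac Cn\sum_{k\notin\Gamma}\hat G(k)^2 .
\end{equation}
Consequently,
\begin{equation}\label{eq:deriv}
\Big|\partial_\mu\Big(\lambda_L-\frac{b(\sigma)}{2n}\sum_{k\in\Gamma}S(k)\Big)\Big|\le o(\mu^{-1/2})+C\mu^{-1/4}\Big(\frac1n\sum_{k\notin\Gamma}\hat G(k)^2\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi^\circ:=\phi-\E\phi_0$, and let $\Pi$ be the projection onto the frequencies in $\Gamma$. By \eqref{eq:ward},
\[
\partial_x(X-b(\sigma)Q_\Gamma)=(f^*_x-\E f^*)+(b_L-b(\sigma))\phi^\circ_x+b(\sigma)((1-\Pi)\phi^\circ)_x .
\]
All three terms are bounded in $L^4$, the last one because it is affine. We apply \eqref{eq:BL} and Lemma~\ref{lem:linear}. The third term gives the sum in \eqref{eq:quad}. The second gives $o(\mu^{-1/2})$, by \eqref{eq:bL}.

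For the first term, use $S_{f^*}\le C\mu^{-1/2}$ when $|k|\le\mu^{1/6}$, and $n^{-1}\sum_kS_{f^*}(k)=\Var f^*\le C$ for the remaining $k$. This gives
\[
\frac1n\sum_k\hat G(k)S_{f^*}(k)\le C\mu^{-1/2}\mu^{1/6}+C\mu^{-1/3}=o(\mu^{-1/2}).
\]
This proves \eqref{eq:quad}. The derivative in \eqref{eq:deriv} equals $-n^{-1}\Cov(X,X-b(\sigma)Q_\Gamma)$, and $\Var X\le Cn\mu^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
Let $d=3$. Fix $K\ge1$, and take $\Gamma=\{0<|k|\le K\sqrt\mu\}$. Keeping $\Gamma$ fixed, integrate \eqref{eq:deriv} over $[\mu',\mu]$. Let $L\to\infty$ and then $\mu'\downarrow0$. The integral of the right side is at most $(o(1)+CK^{-1/2})\sqrt\mu$. Evaluating $S(k)$ at both endpoints by Lemma~\ref{lem:hom}, we get
\[
\lambda(0,\sigma)-\lambda(\mu,\sigma)=\frac{b(\sigma)}2\int_{|k|\le K\sqrt\mu}\frac{dk}{(2\pi)^3}\Big(\frac1{\bar a|k|^2}-\frac1{\bar a|k|^2+b(\sigma)\mu}\Big)+\big(o(1)+O(K^{-1/2})\big)\sqrt\mu .
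\]
Letting $\mu\downarrow0$ and then $K\to\infty$, and evaluating the integral as in \eqref{eq:formal}, we find
\begin{equation}\label{eq:lambda}
\lambda(0,\sigma)-\lambda(\mu,\sigma)=\frac{1+o(1)}{8\pi}\Big(\frac{b(\sigma)}{\bar a}\Big)^{3/2}\sqrt\mu .
\end{equation}

We turn to the magnetization. By \eqref{eq:ward}, $\Cov(\sum_xW'(\phi_x),X)=0$. Hence Lemma~\ref{lem:linear} gives
\[
b_L|\Cov(M,X)|=\Big|\Cov\Big(\sum_xf^*_x,X\Big)\Big|\le Cn\mu^{-1/2}.
\]
Put $m:=m(\mu,\sigma)$ and $m_0:=m(0,\sigma)$. Integration in $\mu$ gives $|m-m_0|\le C\sqrt\mu$. Since $u'(m_0)=\sigma$, it follows that
\[
u(m)-\sigma m=u(m_0)-\sigma m_0+O(\mu)=\lambda(0,\sigma)+O(\mu).
\]
With \eqref{eq:lambda}, this is the first claim.

For the second claim, $\partial_\sigma\E\phi_0=\mu S(0)=(1+o(1))/b(\sigma)$, while $\partial_\sigma m_0=1/b(\sigma)$. Both magnetizations vanish at $\sigma=0$, so $m=(1+o(1))m_0$. The function $u'(s)/s$ is continuous and positive, so $u'(m)=(1+o(1))\sigma$.

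Now let $d\ge4$ and $\sigma=0$, so that $\partial_\mu\lambda_L=-n^{-1}\Var X$. The upper bounds follow from Lemma~\ref{lem:linear}. The lower bound for $d\ge5$ follows from \eqref{eq:lower}.

For $d=4$, let $T$ be the Fourier multiplier $\hat G(k)\one(|k|\le\mu^{1/4})$. We test \eqref{eq:HS} with multiples of $v:=T\phi$. On the support of the multiplier, $S\asymp\hat G$ and $S_{f^*}\le C\B=o(\hat G)$. Hence $\E\langle\partial X,v\rangle\ge c\tr T^2$. The first two terms of $\cE(v)$ are at most $C\tr T^2$. For the third, integration by parts gives
\[
\mu\E[W''(\phi_0)v_0^2]=\mu\E\big[W'(\phi_0)(v_0^2\,\partial_0\cH-2v_0T_{00})\big]\le C\mu(\|v_0\|_2^2+T_{00}^2)\le\frac Cn\tr T^2 .
\]
Thus $\Var X\ge c\tr T^2\ge cn\ln(1/\mu)$ for small $\mu$ and large $L$. Integration in $\mu$ completes the proof.
\end{proof}

\subsection{The critical window}\label{sec:window}

Here $d=3$ and $\sigma=0$, and we omit $\sigma$ from the notation. To locate the window, we need to compare the torus with infinite volume to a precision better than $1/L$.

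\begin{lemma}\label{lem:size}
We have $|\lambda_L(\mu)-\lambda(\mu)|\le C\mu^{-1/4}L^{-3/2}$.
\end{lemma}

\begin{proof}
By summation over the sizes $2^iL$, it suffices to prove this bound for $|\lambda_L(\mu)-\lambda_{2L}(\mu)|$. Couple the two measures by Lemma~\ref{lem:couple}, with $\varepsilon=C\delta_L$.

Both fields are centred, so $\E(\av_\ell\varphi_0)^2\le C/\ell$ by Lemma~\ref{lem:rough}. Comparing $\varphi_x$ with its average over a cube of side $\ell\le s$ gives
\begin{equation}\label{eq:poinc}
\E\sum_{x\in B_{r+s}}\varphi_x^2\le C\ell^2D(r+2s)+CL^3/\ell,\qquad r+2s\le L/3 .
\end{equation}
Take $\ell$ to be a small constant multiple of $s$, rounded up, and insert this in Lemma~\ref{lem:couple}. For $s$ larger than a constant we obtain
\[
D(r)\le\tfrac1{16}D(r+2s)+C(L/s)^3 .
\]
Iterate this from $r=\lfloor L/10\rfloor$ with $s_i=\lfloor2^{-i}L/20\rfloor$, until $s_i$ reaches that constant. The inhomogeneous terms sum to at most $C\sum_i8^i16^{-i}$. The remainder is at most $CL^{-4}\cdot L^3$. Hence $D(\lfloor L/10\rfloor)\le C$.

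Let $0\le\zeta\le1$ be supported in $B_{L/30}$, with $|\nabla\zeta|\le C/L$ and $\sum_x\zeta_x\ge cn$. The bound on $D$, together with \eqref{eq:poinc} for $r=s=\ell=\lfloor L/30\rfloor$, gives
\[
\E\big[\|\nabla(\zeta\varphi)\|^2+L^{-2}\|\zeta\varphi\|^2\big]\le C .
\]
Let $G_0:=(-\Delta+L^{-2})^{-1}$ on the first torus. By \eqref{eq:ward} and \eqref{eq:SW},
\[
\E\langle W_1'(\phi^1),G_0W_1'(\phi^1)\rangle\le C\sum_k\hat G_0(k)\big(\hat G(k)+\B\big)\le Cn\mu^{-1/2}.
\]
Convexity of $W_1$ and the Cauchy--Schwarz inequality now give
\[
(\lambda_L-\lambda_{2L})\sum_x\zeta_x\le\E\langle W_1'(\phi^1),\zeta\varphi\rangle+Cn\delta_L\le Cn^{1/2}\mu^{-1/4}.
\]
The opposite inequality follows in the same way on the second torus.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:joint}]
\emph{Step 1: the field.} Let $f(x)=\sum_zf_ze^{2\pi iz\cdot x}$ be a real trigonometric polynomial, and put $Y:=\sqrt{\bar a}L^{-5/2}\sum_xf(x/L)\phi_x$. With $k=2\pi z/L$, formula \eqref{eq:bloch} gives
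\[
\langle v^Y,\partial Y\rangle=\frac1n\sum_xf(x/L)\sum_zf_ze^{ik\cdot x}\,\frac{\bar aS(k)}{L^2}\,w^k_x .
\]
By Lemma~\ref{lem:hom} and \eqref{eq:wconv}, this converges in $L^1$ to the constant $\Sigma:=\sum_zc_z|f_z|^2$. Therefore
\[
\frac d{dt}\E e^{itY}=i\E[Ye^{itY}]=-t\,\E\big[e^{itY}\langle v^Y,\partial Y\rangle\big]=-t\Sigma\,\E e^{itY}+o(1),
\]
locally uniformly in $t$. So $Y$ is asymptotically normal with variance $\Sigma$, and $\Phi_L\to\Phi$ in finite-dimensional distributions.

\emph{Step 2: the fluctuations of $N$.} Let $\Gamma:=\{2\pi z/L:|z|\le P\}$. Then $n^{-1}\sum_{k\notin\Gamma}\hat G(k)^2\le CL/P$, and \eqref{eq:quad} becomes
\[
\Var\Big(\frac{2\bar a}{bL^2}X-\sum_{|z|\le P}|\Phi_L(z)|^2\Big)\le o(1)+\frac CP .
\]
We have $\E|\Phi_L(z)|^2\to c_z$ and $\E|X-N|\to0$. Letting $P\to\infty$, we see that $\big(\Phi_L,\frac{2\bar a}{bL^2}(N-n\lambda_L(\mu_L))\big)$ converges to $(\Phi,\Q-c_*)$.

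\emph{Step 3: the mean of $N$.} It remains to show that $\frac{2\bar aL}b(\lambda_L(\mu_L)-\rho_c)\to c_*$. Fix $K>1$. Integrate \eqref{eq:deriv} over $[\mu_L,K\mu_L]$ with the same $\Gamma$. The error is at most $C_KL^{-1}(o(1)+P^{-1/2})$. By Lemma~\ref{lem:hom}, after letting $L\to\infty$ and then $P\to\infty$,
\begin{align*}
\frac{2\bar aL}b\big(\lambda_L(\mu_L)-\lambda_L(K\mu_L)\big)&\to\sum_{z\in\Z^3}\Big(\frac1{1+4\pi^2|z|^2}-\frac1{K+4\pi^2|z|^2}\Big)\\
&=\frac{\sqrt K-1}{4\pi}+\sum_{y\ne0}\frac{e^{-|y|}-e^{-\sqrt K|y|}}{4\pi|y|},
\end{align*}
where the equality is Poisson summation. Lemma~\ref{lem:size} and \eqref{eq:lambda} give
\[
L\,|\lambda_L(K\mu_L)-\lambda(K\mu_L)|\le CK^{-1/4},\qquad\frac{2\bar aL}b\big(\lambda(K\mu_L)-\rho_c\big)\to-\frac{\sqrt K}{4\pi},
\]
with $C$ independent of $K$. When the three differences are added, the terms in $\sqrt K/(4\pi)$ cancel. Letting $K\to\infty$ leaves $c_*$.
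\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} J.~Aru and A.~Korzhenkova. The spherical model and the large-$N$ limit of the spin $O(N)$ model via the Gaussian free field. arXiv:2405.04501, 2024.

\bibitem{BK} T.~H. Berlin and M.~Kac. The spherical model of a ferromagnet. \emph{Phys. Rev.}, 86:821--835, 1952.

\bibitem{Borell} C.~Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.}, 12:239--252, 1974.

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.}, 22:366--389, 1976.

\bibitem{Brezin} E.~Br\'ezin. An investigation of finite size scaling. \emph{J. Physique}, 43:15--22, 1982.

\bibitem{DR} J.-D. Deuschel and P.-F. Rodriguez. A Ray--Knight theorem for $\nabla\phi$ interface models and scaling limits. arXiv:2206.14805, 2022.

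\bibitem{DK} P.~S. Dey and D.~Kim. Curie--Weiss model under $\ell^p$ constraint and a generalized Hubbard--Stratonovich transform. arXiv:2407.04875, 2024.

\bibitem{Fisher} M.~E. Fisher. Renormalization of critical exponents by hidden variables. \emph{Phys. Rev.}, 176:257--272, 1968.

\bibitem{FKG} C.~M. Fortuin, P.~W. Kasteleyn, and J.~Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.}, 22:89--103, 1971.

\bibitem{FS} T.~Funaki and H.~Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.}, 185:1--36, 1997.

\bibitem{GOS} G.~Giacomin, S.~Olla, and H.~Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. \emph{Ann. Probab.}, 29:1138--1172, 2001.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.}, 74:349--409, 1994.

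\bibitem{Joyce} G.~S. Joyce. Critical properties of the spherical model. In \emph{Phase Transitions and Critical Phenomena}, volume~2. Academic Press, 1972.

\bibitem{Kos} K.~Koskinen. Infinite volume Gibbs states of the generalized mean-field orthoplicial model. arXiv:2310.02899, 2023.

\bibitem{Ledoux} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

\bibitem{Luk} J.~Lukkarinen. Multi-state condensation in Berlin--Kac spherical models. \emph{Comm. Math. Phys.}, 373:389--433, 2020.

\bibitem{NS} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.}, 183:55--84, 1997.

\bibitem{Pre} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)}, 34:335--343, 1973.

\bibitem{Rock} R.~T. Rockafellar. \emph{Convex Analysis}. Princeton University Press, 1970.

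\end{thebibliography}
\end{document}
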